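\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{warn}[thm]{Warning}

\newcommand{\sH}{\mathcal{H}}
\newcommand{\Hd}{\mathcal{H}^{\delta}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tot}{Tot}

\title{Lax fibers, the Mather--Thurston theorem, and the Hilbert cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove the Mather--Thurston theorem for all Hilbert cube
  manifolds.  In particular, the homeomorphism group of the Hilbert
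  cube is acyclic as a discrete group.  The proof compares strict and
  lax fibers, and uses neither Haefliger's classifying space nor an
  induction on dimension.  We then show that the homeomorphism group
  of a compact Hilbert cube manifold has the same real bounded
  cohomology as its group of simple self-homotopy equivalences.
  Together these results determine which characteristic classes of
  such manifolds are bounded on flat bundles.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mather \cite{Mat71} showed that the compactly supported homeomorphisms
of $\bR^n$ form an acyclic group: as a discrete group, it has the
integral homology of a point.  The global form of this fact is the
Mather--Thurston theorem \cite{Thu74,McD80}.  Write $\sH(M)$ for the
group of compactly supported homeomorphisms of $M$, with its topology,
and $\Hd(M)$ for the same group made discrete.  If $M$ is a
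finite-dimensional manifold, then $B\Hd(M) \to B\sH(M)$ is a homology
isomorphism.  Beyond manifolds, Sergiescu and Tsuboi \cite{ST96}
proved that the homeomorphism group of the $n$-dimensional Menger
compactum is acyclic for every finite $n$.

The Hilbert cube $Q=[0,1]^{\mathbb{N}}$ is the limiting case of both
the discs and the Menger compacta, and neither theorem reaches it.
Its homeomorphism group is contractible \cite{Ren71} and simple
\cite{And62,Won67}, which suggests that it is acyclic.  As far as we
know, its homology has not been determined in any degree above one.
We solve this problem for $Q$ and for every manifold modeled on $Q$.
The following result is a special case of Theorem~\ref{thm:general}.

\begin{thm}\label{thm:main}
  For every Hilbert cube manifold $M$, the homotopy fiber of
  \[
  B\Hd(M) \to B\sH(M)
  \]
  is acyclic.  Hence this map is a homology isomorphism for every
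  system of local coefficients on the target.
\end{thm}

\begin{cor}\label{cor:cube}
  The homeomorphism group of the Hilbert cube is acyclic.
\end{cor}

By a theorem of Edwards, $X\times Q$ is a Hilbert cube manifold for
every compact absolute neighborhood retract $X$; see \cite{Cha76}.
Thus any bundle with fiber $X$ over a CW complex becomes flat after we
multiply the fiber by $Q$ and pull back along a suitable acyclic map.

\subsection{Strict and lax fibers}

Our method has a parallel in the work of Gurski, Johnson, and Osorno
\cite{GJO} on group completion.  They compare the strict fiber of a
2-categorical opfibration with a lax version, in which an equality is
replaced by a chosen arrow.  The strict fiber is the one whose
homology can be recognized.  The lax fiber is the one that fits into a
double complex with a collapsing spectral sequence.  We do not invoke
their theorems, but we make a similar comparison for homeomorphism groups.

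Let $F(M)$ be the homotopy fiber in Theorem~\ref{thm:main}, regarded
as the space of flat product bundles with fiber $M$.  For a closed set
$A\subset M$, the bundles that are trivial near $A$ form a strict
fiber, namely $F(M\setminus A)$.  A point of the lax fiber is a bundle
together with an isotopy that makes it trivial near $A$.  The two are
weakly equivalent, and isotopy extension shows that every small
simplex of $F(M)$ lifts to the lax fiber.  This gives a spectral
sequence (Theorem~\ref{thm:ss}), from which it follows that the lowest
nonzero reduced homology of $F$ is generated locally.  Mather's
argument then shows that there is nothing to generate it.

\subsection{Bounded cohomology}

For a compact Hilbert cube manifold $M$, let $\sE(M)$ be the group of
homotopy classes of homeomorphisms of $M$.  There is a finite complex
$K$ with $M\cong K\times Q$, and $\sE(M)$ is the group of simple
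self-homotopy equivalences of $K$ \cite{Cha76}.  For a subgroup
$\Lambda\le\sE(M)$, let $\sH_\Lambda(M)$ consist of the homeomorphisms
whose class lies in $\Lambda$.  Our second result, proved in
Section~\ref{sec:bounded-proof}, concerns bounded cohomology $H^*_b$
with trivial real coefficients.

\begin{thm}\label{thm:bounded}
  For every compact Hilbert cube manifold $M$ and every
  $\Lambda\le\sE(M)$, the projection induces an isomorphism
  \[
  H^*_b(\Lambda)\xrightarrow{\ \cong\ }H^*_b\big(\Hd_\Lambda(M)\big).
  \]
  In particular, $H^k_b(\Hd(Q))=0$ for all $k>0$.
\end{thm}

Call an ordinary real cohomology class of a discrete group
\emph{bounded} if it has a bounded representative.  The two theorems
combine to decide which characteristic classes satisfy an inequality
of Milnor--Wood type.

\begin{cor}\label{cor:MW}
  The restriction of $\xi\in H^*(B\sH_\Lambda(M);\bR)$ to
  $\Hd_\Lambda(M)$ is bounded if and only if $\xi$ is pulled back from
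  a bounded class of $\Lambda$.
\end{cor}

\begin{warn}
  Theorem~\ref{thm:bounded} is false for finite-dimensional manifolds.
  The Euler class of flat oriented circle bundles is bounded, and the
  identity component of the homeomorphism group of a closed oriented
  surface of positive genus has many quasimorphisms \cite{BHW22}.  In
  contrast, Corollary~\ref{cor:MW} shows that the Euler class of flat
  oriented $(S^1\times Q)$-bundles is unbounded.
\end{warn}

\subsection{Relation to other work}

The proofs of the Mather--Thurston theorem by Thurston \cite{Thu74}
and by Segal and McDuff \cite{Seg78,McD80} compare $F(M)$ with a space
of sections whose fiber is Haefliger's classifying space.  The general
frameworks of Kupers \cite{Kup} and Nariman \cite{Nar} do the same for
sheaves on $n$-manifolds.  These arguments depend on the dimension
being finite.  The idea of covering $F(M)$ by subcomplexes with
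restricted support is Thurston's fragmentation, and Nariman
\cite{Nar20} has used cutting along submanifolds to reprove the
theorem in low dimensions.  Our argument differs in that it cuts along
arbitrary closed sets and inducts only on homological degree.

In bounded cohomology, the known computations include the compactly
supported homeomorphisms of $\bR^n$ \cite{MM85}, the circle
\cite{MN23}, and all homeomorphisms of Euclidean spaces and of discs
relative to their boundary \cite{FMN}.  We take the double complex in
Section~\ref{sec:bounded-proof} from Monod and Nariman \cite{MN23}.
Contracting a poset by first shrinking its elements and then finding
an upper bound is a device used in \cite{dlHM83,FMN}.  What is
particular to our setting is the poset of Section~\ref{sec:walls},
which is contracted by means of Z-sets.

\subsection*{Outline}
Section~\ref{sec:fibers} defines strict and lax fibers and compares
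them.  Section~\ref{sec:ss} constructs the spectral sequence and
proves Theorem~\ref{thm:main} and Corollary~\ref{cor:cube}.
Section~\ref{sec:bounded} recalls what we need about Z-sets and proves
Theorem~\ref{thm:bounded} and Corollary~\ref{cor:MW}.

\section{Strict and lax fibers}\label{sec:fibers}

We fix a simplicial model for $F(X)$ in Section~\ref{sec:conventions},
and put isotopy extension into the form we need in
Section~\ref{sec:iep}.  The comparison of strict and lax fibers is in
Section~\ref{sec:comparison}.

\subsection{Definitions and conventions}\label{sec:conventions}

We use the following conventions throughout.
\begin{itemize}
\item The spaces whose homeomorphisms we consider are separable,
  metrizable, and locally compact.
\item A \emph{Hilbert cube manifold} is such a space in which every
  point has an open neighborhood homeomorphic to an open subset of
  $Q$.
\item Families of maps are jointly continuous.  For a family of
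  homeomorphisms we ask the same of the inverses.
\item We write $v_0$ for the initial vertex of $\Delta^p$, and $C_*$
  for unnormalized integral chains.
\end{itemize}

\begin{defn}\label{defn:F}
  Let $\sH(X)$ be the simplicial group whose $p$-simplices are the
  families $(g_s)_{s\in\Delta^p}$ of homeomorphisms of $X$ that are
  all the identity outside one compact set.  Let $\Hd(X)$ be the
  subgroup of constant families, and let
  \[
  F(X)=\sH(X)/\Hd(X)
  \]
  be the simplicial set of cosets $g\Hd(X)$.  The group $\sH(X)$ acts
  on $F(X)$ from the left.
\end{defn}

For compact $X$, the group $\sH(X)$ is the singular complex of the
homeomorphism group with the compact-open topology.  In general we
take Definition~\ref{defn:F} as the meaning of $\sH(X)$ in
Theorem~\ref{thm:main}.  Since $\Hd(X)$ acts freely on $\sH(X)$, the
quotient $F(X)$ is the homotopy fiber of $B\Hd(X)\to B\sH(X)$.  Every
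simplex of $F(X)$ has a unique \emph{normalized} representative, one
with $g_{v_0}=1$.  In particular $F(X)$ has a single vertex.

\begin{lem}\label{lem:basic}
  For $U\subset X$ open, extension by the identity makes $F(U)$ a
  subcomplex of $F(X)$ that is preserved by $\sH(U)$.  Moreover:
  \begin{enumerate}
  \item $F(U)\cap F(V)=F(U\cap V)$;
  \item $F(U\cup V)\cong F(U)\times F(V)$ if $U$ and $V$ are disjoint;
  \item $F$ preserves directed unions of open sets.
  \end{enumerate}
\end{lem}
\begin{proof}
  A simplex lies in $F(U)$ exactly when its normalized representative
  lies in $\sH(U)$.  Each claim therefore follows from the same claim
  for $\sH$.
\end{proof}

\subsection{Isotopy extension}\label{sec:iep}

\begin{defn}\label{defn:iep}
  A space $X$ has the \emph{isotopy extension property} if the
  following holds.  Let $C\subset U\subset X$ with $C$ compact and $U$
  open, and let $f_s\colon U\to X$, for $s\in\Delta^p$, be a family of
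  open embeddings such that $f_{v_0}$ is the inclusion.  Then there is
  a family of homeomorphisms $a_s$ of $X$ with $a_{v_0}=1$ and
  $a_s|_C=f_s|_C$ for all $s$.
\end{defn}

Fathi and Visetti proved that the deformation theorem of
\v{C}ernavski\u{\i}, Edwards, and Kirby holds for Hilbert cube
manifolds.  Siebenmann had shown that such a deformation theorem
implies isotopy extension with parameters.

\begin{thm}[{\cite{FV76}, \cite[\S6]{Sie72}}]\label{thm:iep}
  Every Hilbert cube manifold has the isotopy extension property.
\end{thm}

We need a version for closed sets, with control on supports.

\begin{lem}\label{lem:extend}
  Suppose $X$ has the isotopy extension property, and let
  $A\subset L\subset X$ with $A$ closed and $L$ open.  Let
  $g\in\sH(X)_p$ satisfy $g_{v_0}=1$ and $g_s(A)\subset L$ for all
  $s$.  Then there is $a\in\sH(L)_p$ with $a_{v_0}=1$ such that
  $a_s=g_s$ on a neighborhood of $A$ independent of $s$.
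\end{lem}
\begin{proof}
  Let $K$ be a compact set outside which every $g_s$ is the identity,
  so that $g_s(K)=K$.  Choose a relatively compact open neighborhood
  $V$ of $A\cap K$ for which the compact set
  $T=\bigcup_s g_s(\overline V)$ lies in $L$.  Choose an open set
  $O\supset T$ whose closure is a compact subset of $L$.

  On $U=V\cup(X\setminus(K\cap T))$, define $f_s$ to be $g_s$ on $V$
  and the identity on $X\setminus(K\cap T)$.  Since $V\subset T$, the
  overlap misses $K$, so the two definitions agree.  The map $f_s$ is
  open.  It is injective because it carries the remaining part
  $V\cap K$ of $U$ into $K\cap T$.  Note that $f_s=g_s$ on the
  neighborhood $V\cup(X\setminus K)$ of $A$, and that $f_s$ is the
  identity on the neighborhood $X\setminus T$ of the frontier $\Fr O$.

  Apply Definition~\ref{defn:iep} to a compact neighborhood $C$ of
  $(A\cap\overline O)\cup\Fr O$ in $U$.  The resulting homeomorphisms
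  $a'_s$ are the identity near $\Fr O$.  They preserve $O$, because
  $\Delta^p$ is connected and $a'_{v_0}=1$.  Let $a_s$ equal $a'_s$ on
  $\overline O$ and the identity elsewhere.  Then $a_s=f_s=g_s$ near
  $A\cap O$.  The set $A\setminus O$ misses $K$, so both $a_s$ and
  $g_s$ are the identity near it.
\end{proof}

\subsection{Comparison of strict and lax fibers}\label{sec:comparison}

\begin{defn}
  A \emph{cutting system} of size $m$ in $X$ consists of pairwise
  disjoint open sets $L_1,\dots,L_m$ and subsets $A_t\subset L_t$ that
  are closed in $X$.  For $S\subset\{1,\dots,m\}$ we put
  $A_S=\bigcup_{t\in S}A_t$, and we call $F(X\setminus A_S)$ the
  \emph{strict fiber} at $S$.
\end{defn}

Fix a cutting system.  Let $P_t$ be the simplicial group whose
$p$-simplices are the families $(\gamma_{s,\tau})$ of homeomorphisms,
indexed by $\Delta^p\times[0,1]$, that have a common compact support
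in $L_t$ and satisfy $\gamma_{s,0}=1$.  Evaluation at $\tau=1$ gives a
homomorphism $e\colon P_t\to\sH(L_t)$.  A $p$-simplex of $\Delta[1]$
is an affine function $u\colon\Delta^p\to[0,1]$, and the formula
$(\gamma,u)\mapsto(\gamma_{s,u(s)\tau})$ is a simplicial contraction
of $P_t$.

\begin{defn}\label{defn:lax}
  The \emph{lax fiber} at $t$ is the simplicial set
  \[
  Y_t=\big\{(\sigma,\gamma)\in F(X)\times P_t \;:\;
  (e\gamma)^{-1}\sigma\in F(X\setminus A_t)\big\}.
  \]
  The lax fiber $Y_S$ at $S$ is the fiber product over $F(X)$ of the
  $Y_t$ with $t\in S$.  For $S'\subset S$ there is a projection
  $Y_S\to Y_{S'}$.
\end{defn}

\begin{prop}\label{prop:strict-lax}
  The inclusion
  \[
  F(X\setminus A_S)\to Y_S,\qquad \sigma\mapsto(\sigma,(1)_{t\in S}),
  \]
  is a weak equivalence.  It is natural in $S$ and commutes with the
  maps to $F(X)$.
\end{prop}
\begin{proof}
  Given $\gamma_t\in P_t$ for $t\in S$, the elements $a_t=e\gamma_t$
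  commute, since their supports are disjoint.  Let $a$ be their
  product.  For $t'\neq t$ we have $a_{t'}\in\sH(X\setminus A_t)$, so
  $a_{t'}$ preserves $F(X\setminus A_t)$.  Thus $a_t^{-1}\sigma$ lies
  in $F(X\setminus A_t)$ if and only if $a^{-1}\sigma$ does.  By
  Lemma~\ref{lem:basic}(1), the assignment
  $(\sigma,(\gamma_t))\mapsto(a^{-1}\sigma,(\gamma_t))$ is an
  isomorphism
  \[
  Y_S\cong F(X\setminus A_S)\times\prod_{t\in S}P_t.
  \]
  Under it, our map is the inclusion of the first factor, and each
  $P_t$ is contractible.  The last sentence is clear from the
  definitions.
\end{proof}

The advantage of the lax fiber is that it contains a lift of every
sufficiently small simplex.

\begin{defn}
  A simplex of $F(X)$ represented by $g$ is \emph{small} if
  $g_sg_{s'}^{-1}(A_t)\subset L_t$ for all $s$, $s'$, and $t$.  This
  does not depend on the representative.  The small simplices form a
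  subcomplex $F^{\sm}$.
\end{defn}

\begin{lem}\label{lem:small}
  \leavevmode
  \begin{enumerate}
  \item The map $H_*(F^{\sm})\to H_*(F(X))$ is surjective.
  \item If $X$ has the isotopy extension property, then every small
    simplex lifts to every $Y_t$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Simplices of $F(X)$ can be pulled back along all affine maps.  Hence
  barycentric subdivision acts on $C_*(F(X))$, and it is chain
  homotopic to the identity by the usual formula.  Let $g$ be
  supported in a compact set $K$.  Points of $A_t\setminus K$ are
  fixed and $A_t\cap K$ is compact.  So the pairs $(s,s')$ with
  $g_sg_{s'}^{-1}(A_t)\subset L_t$ for all $t$ form an open
  neighborhood of the diagonal in $\Delta^p\times\Delta^p$.  Therefore
  every cycle becomes small after finitely many subdivisions, which
  proves (1).

  For (2), let $g$ be the normalized representative of a small simplex
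  $\sigma$.  Then $g_s(A_t)\subset L_t$, and Lemma~\ref{lem:extend}
  gives $a\in\sH(L_t)$ with $a_{v_0}=1$ and $a^{-1}g$ equal to the
  identity near $A_t$.  Thus $a^{-1}\sigma\in F(X\setminus A_t)$.  The
  path $\gamma_{s,\tau}=a_{(1-\tau)v_0+\tau s}$ satisfies $e\gamma=a$,
  so $(\sigma,\gamma)$ is a lift.
\end{proof}

\section{Homology spectral sequence for a cutting system}\label{sec:ss}

In Section~\ref{sec:double} we assemble the lax fibers into a double
complex and deduce that the lowest reduced homology of $F(X)$ is
generated locally.  Section~\ref{sec:cones} supplies the local
computation, and Section~\ref{sec:main-proof} puts the two together.

\subsection{Constructing the spectral sequence}\label{sec:double}

For a diagram of simplicial sets $Z_S$, contravariant in the nonempty
subsets $S\subset\{1,\dots,m\}$, let $T(Z)$ be the total complex of
the double complex
\[
E^0_{p,q}=\bigoplus_{|S|=p+1}C_q(Z_S).
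\]
The differential in $p$ is the alternating sum of the maps that omit
one element of $S$.

\begin{thm}\label{thm:ss}
  Let $X$ have the isotopy extension property, and fix a cutting
  system of size $m$.  There is a first quadrant spectral sequence
  with
  \[
  E^1_{p,q}=\bigoplus_{|S|=p+1}H_q\big(F(X\setminus A_S)\big)
  \]
  whose abutment in total degree $k$ surjects onto $H_k(F(X))$ for
  every $k<m$.  The resulting map $E^1_{0,k}\to H_k(F(X))$ is induced
  by the inclusions.
\end{thm}
\begin{proof}
  Take the spectral sequence of $T(Y)$ that begins with homology in
  the $q$ direction.  Proposition~\ref{prop:strict-lax} identifies its
  $E^1$ page and the stated map.  It remains to show that the
  augmentation $T(Y)\to C_*(F(X))$ is surjective on $H_k$ for $k<m$.
  Let $Y^{\sm}_S\subset Y_S$ be the preimage of $F^{\sm}$.  By
  Lemma~\ref{lem:small}(1), it suffices to show this for
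  $T(Y^{\sm})\to C_*(F^{\sm})$.

  Adjoin $C_*(F^{\sm})$ to the double complex of $Y^{\sm}$ as the
  column $p=-1$, and take homology in the $p$ direction first.  For a
  small $q$-simplex $\sigma$, let $Y_t(\sigma)$ be its set of lifts to
  $Y_t$.  The $q$th row is the direct sum over $\sigma$ of the
  complexes
  \[
  \bigotimes_{t=1}^m\big(\bZ[Y_t(\sigma)]\to\bZ\big),
  \]
  graded so that $\bZ^{\otimes m}$ has $p=-1$.  By
  Lemma~\ref{lem:small}(2), each map $\bZ[Y_t(\sigma)]\to\bZ$ is a
  split surjection.  So the rows have homology only at $p=m-1$, and
  the augmented total complex has no homology in degrees below $m-1$.
  The cokernel of $H_k(T(Y^{\sm}))\to H_k(F^{\sm})$ embeds in its
  homology in degree $k-1$, and so vanishes for $k<m$.
\end{proof}

\begin{cor}\label{cor:local}
  Let $k\geq1$.  Suppose that every open set $U\subset X$ has the
  isotopy extension property and satisfies $\widetilde H_q(F(U))=0$
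  for $q<k$.  Then for any open cover $\{U_i\}$ of $X$, the map
  \[
  \bigoplus_i H_k(F(U_i))\to H_k(F(X))
  \]
  is surjective.
\end{cor}
\begin{proof}
  The hypotheses pass to open subsets.  By Lemma~\ref{lem:basic}(3)
  and induction on the size of a finite cover, we may assume that the
  cover has two members $V$ and $W$.  Choose a continuous function
  $f\colon X\to[0,1]$ equal to $0$ on $X\setminus W$ and to $1$ on
  $X\setminus V$.  Choose $k+1$ disjoint open intervals
  $J_t\subset(0,1)$ and points $r_t\in J_t$.  The sets
  $L_t=f^{-1}(J_t)$ and $A_t=f^{-1}(r_t)$ form a cutting system of
  size $k+1$.

  In the spectral sequence of Theorem~\ref{thm:ss}, the row $q=0$ of
  $E^1$ is the chain complex of a simplex, so $E^2_{k,0}=0$.  The rows
  $0<q<k$ vanish by hypothesis.  Hence the groups
  $H_k(F(X\setminus A_t))$ generate $H_k(F(X))$.  Now $X\setminus A_t$
  is the disjoint union of $\{f<r_t\}\subset V$ and
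  $\{f>r_t\}\subset W$.  Lemma~\ref{lem:basic}(2) and the K\"unneth
  theorem give
  \[
  H_k(F(X\setminus A_t))=H_k\big(F(\{f<r_t\})\big)\oplus
  H_k\big(F(\{f>r_t\})\big),
  \]
  and the claim follows.
\end{proof}

\subsection{Split cones}\label{sec:cones}

The \emph{open cone} on a nonempty compact space $N$ is
$cN=(N\times[0,\infty))/(N\times\{0\})$.  We write $v$ for its vertex
and $r$ for the radial coordinate.

\begin{defn}
  A \emph{split cone} is an open cone that is also homeomorphic to
  $N'\times\bR$ for some space $N'$.
\end{defn}

\begin{lem}\label{lem:displace}
  For every compact set $K\subset N'\times\bR$ there is
  $\theta\in\Hd(N'\times\bR)$ with $\theta^j(K)\cap K=\emptyset$ for
  all $j\geq1$.
\end{lem}
\begin{proof}
  Suppose $K\subset K'\times[-R,R]$ with $K'$ compact.  Let
  $\varphi_\tau$ be the flow of a smooth, nonnegative, compactly
  supported vector field on $\bR$ that equals $1$ on $[-R,R+1]$.  Let
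  $\chi$ be a compactly supported continuous function on $N'$ that
  equals $2R+1$ on $K'$.  Put $\theta(x,y)=(x,\varphi_{\chi(x)}(y))$.
  Then $\theta^j(K)\subset K'\times(R,\infty)$ for $j\geq1$.
\end{proof}

The next proof is Mather's \cite{Mat71}.  We use the algebraic form of
his argument due to Varadarajan and Berrick.

\begin{thm}[\cite{Var85,Ber89}]\label{thm:binate}
  Let $G$ be a group.  Suppose that for each finitely generated
  subgroup $\Gamma$ there are a homomorphism $\psi\colon\Gamma\to G$
  and an element $\phi\in G$ such that $\psi(\Gamma)$ commutes with
  $\Gamma$ and $g\,\psi(g)=\phi^{-1}\psi(g)\phi$ for all $g\in\Gamma$.
  Then $G$ is acyclic.
\end{thm}

\begin{prop}\label{prop:cone}
  If $U$ is a split cone, then $F(U)$ is acyclic.
\end{prop}
\begin{proof}
  Write $U=cN$, and let $\mu_u$ multiply the radial coordinate by
  $u>0$.  Given $g\in\sH(U)_p$ and an affine function
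  $u\colon\Delta^p\to[0,1]$, form the family
  $\mu_{u(s)}g_s\mu_{u(s)}^{-1}$, interpreted as the identity where
  $u(s)=0$.  If $g$ is supported in $\{r\leq R\}$, then the member at
  $s$ is supported in $\{r\leq u(s)R\}$, so the family is continuous.
  This contracts $\sH(U)$.  Therefore $F(U)\simeq B\Hd(U)$.

  Let $\Gamma\le\Hd(U)$ be finitely generated, with support in a
  compact set $K$.  Lemma~\ref{lem:displace}, applied to $K\cup\{v\}$,
  gives $\theta$ with $v\notin\theta^{-1}(K)$.  After conjugating, we
  may thus assume that $K\subset\{a<r<b\}$ for some $0<a<b$.  Let
  $\phi\in\Hd(U)$ be a radial homeomorphism that equals $\mu_{a/b}$ on
  $\{r\leq b\}$.  The sets $\phi^j(K)$, for $j\geq0$, are pairwise
  disjoint and converge to $v$.  Hence
  \[
  \psi(g)=\prod_{j\geq1}\phi^jg\phi^{-j}
  \]
  is a compactly supported homeomorphism for each $g\in\Gamma$.  The
  pair $(\psi,\phi)$ satisfies the hypothesis of
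  Theorem~\ref{thm:binate}.
\end{proof}

\begin{lem}\label{lem:basis}
  Every Hilbert cube manifold has a basis of open sets that are split
  cones.
\end{lem}
\begin{proof}
  Keller \cite{Kel31} proved that $Q$ is homogeneous, and that every
  infinite-dimensional compact convex subset of Hilbert space is
  homeomorphic to $Q$.  We also use the homeomorphisms
  \begin{equation}\label{eq:halfplane}
    [0,1)\times[0,1)\;\cong\;[0,1]\times[0,1)\;\cong\;[0,1)\times\bR,
  \end{equation}
  which hold because each space is a closed half-plane.

  By homogeneity, every point has a neighborhood basis of open sets of
  the form $[0,\varepsilon)^n\times Q$ with $n\geq1$.  By
  \eqref{eq:halfplane}, each is homeomorphic to $U=Q\times[0,1)$, and
  $U\cong U\times\bR$.  The one-point compactifications of $U$ and of
  $cQ$ are the closed cone and the suspension of $Q$.  Both can be
  realized as compact convex sets in Hilbert space, so both are
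  homeomorphic to $Q$.  By homogeneity again, $U\cong cQ$.
\end{proof}

\subsection{The homotopy fiber is acyclic}\label{sec:main-proof}

\begin{thm}\label{thm:general}
  Suppose that every open subset of $X$ has the isotopy extension
  property, and that $X$ has a basis of open sets that are split
  cones.  Then $F(X)$ is acyclic.
\end{thm}
\begin{proof}
  We show by induction on $k$ that $\widetilde H_k(F(U))=0$ for all
  open sets $U\subset X$.  The case $k=0$ holds because $F(U)$ has one
  vertex.  Suppose the claim holds in degrees below $k$, and cover $U$
  by split cones $U_i$.  By Corollary~\ref{cor:local}, the groups
  $H_k(F(U_i))$ generate $H_k(F(U))$.  They vanish by
  Proposition~\ref{prop:cone}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and
    Corollary~\ref{cor:cube}]
  Open subsets of a Hilbert cube manifold are Hilbert cube manifolds.
  So Theorem~\ref{thm:iep} and Lemma~\ref{lem:basis} verify the
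  hypotheses of Theorem~\ref{thm:general}.  The corollary follows
  because $\sH(Q)$ is contractible \cite{Ren71}.
\end{proof}

\begin{rmk}
  Locally finite polyhedra have the isotopy extension property
  \cite{Sie72}.  Theorem~\ref{thm:general} therefore also applies to a
  polyhedron in which each point has a neighborhood of the form
  $\bR\times cN$, with the point corresponding to $(0,v)$.  For
  finite-dimensional manifolds it gives another proof of the classical
  theorem.
\end{rmk}

\section{Bounded cohomology}\label{sec:bounded}

In this section $M$ is a nonempty compact Hilbert cube manifold.  We
again cut along closed sets, now copies of $M$ itself, and let the
discrete group permute them.  After some background in
Section~\ref{sec:Z}, we show in Section~\ref{sec:walls} that these
cuts form a poset with uniformly bounded fillings.  We find the orbits
and stabilizers in Section~\ref{sec:orbits} and conclude in
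Section~\ref{sec:bounded-proof}.

\subsection{Background on Z-sets and collars}\label{sec:Z}

A closed subset $Z$ of a compact Hilbert cube manifold $N$ is a
\emph{Z-set} if the identity of $N$ is a uniform limit of maps into
$N\setminus Z$.  A \emph{Z-embedding} is an embedding onto a Z-set.
Collared closed subsets are Z-sets, as are closed subsets and finite
unions of Z-sets.  Being a Z-set depends only on a neighborhood of $Z$
in $N$.  These facts and the following theorem are standard.

\begin{thm}[{\cite[\S\S3, 15, 18, 19]{Cha76}}]\label{thm:Z}
  Let $N$ be a compact Hilbert cube manifold and let $B$ be a compact
  metrizable space.
  \begin{enumerate}
  \item The projection $N\times[0,1]\to N$ is homotopic to a
    homeomorphism.
  \item Every map $B\to N$ is homotopic to a Z-embedding.
  \item If $j,j'\colon B\to N$ are homotopic Z-embeddings, then
    $\phi j=j'$ for some homeomorphism $\phi$ of $N$.
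  \end{enumerate}
\end{thm}

We also recall the uniqueness of collars, with its short proof.

\begin{lem}\label{lem:collar}
  Let $B$ be compact, let $c,c'\colon B\times[0,1)\to N$ be open
  embeddings that agree on $B\times\{0\}$, and let $0<b<1$.  There is
  a homeomorphism $\theta$ of $N$, compactly supported in the union of
  the images of $c$ and $c'$, with $\theta c=c'$ on $B\times[0,b]$.
\end{lem}
\begin{proof}
  Form $N^+$ by attaching $B\times[-1,0]$ to $N$ along
  $c|_{B\times\{0\}}$.  Extend $c$ and $c'$ by the identity to open
  embeddings $B\times[-1,1)\to N^+$.  Choose a homeomorphism
  $\lambda\colon[0,1)\to[-1,1)$ that is the identity near $1$ and
  carries $[0,b]$ onto $[-1,0]$.  Let $\theta_c\colon N\to N^+$ be
  $c(1\times\lambda)c^{-1}$ on the image of $c$ and the inclusion
  elsewhere, and define $\theta_{c'}$ likewise.  Both are
  homeomorphisms, and $\theta_cc=\theta_{c'}c'$ on $B\times[0,b]$.
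  Take $\theta=\theta_{c'}^{-1}\theta_c$.
\end{proof}

\subsection{The poset of walls}\label{sec:walls}

By Theorem~\ref{thm:Z}(1), it suffices to prove
Theorem~\ref{thm:bounded} for $X=M\times[-1,1]$.  We write $G=\Hd(X)$
and $\sE=\sE(X)$.  Let $G_*\le G$ consist of the homeomorphisms that
are the identity near $M\times\{0\}$.  Such a homeomorphism preserves
each component of the complement of $M\times\{0\}$.  It is also
homotopic to the identity, because $M\times\{0\}\to X$ is a homotopy
equivalence.  The following notions are therefore well defined.

\begin{defn}
  A \emph{wall} is a coset $w=gG_*$, that is, the germ of some
  $g\in G$ along $M\times\{0\}$.  Its \emph{left side} is the open set
  $L(w)=g(M\times[-1,0))$, and its \emph{class} $\kappa(w)\in\sE$ is
  the homotopy class of $g$.  We write $w<w'$ if
  $\overline{L(w)}\subset L(w')$.  Let $\sW_\bullet$ be the
  semisimplicial $G$-set whose $p$-simplices are the chains
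  $w_0<\dots<w_p$.  A \emph{core} is a subset $g(M\times\{-1\})$ with
  $g\in G$.
\end{defn}

Cores are Z-sets of $X$.  For $-1<r<1$, fix an increasing
homeomorphism $\rho_r$ of $[-1,1]$ with $\rho_r(0)=r$.

\begin{lem}\label{lem:cores}
  \leavevmode
  \begin{enumerate}
  \item If a core $Z$ lies in an open set $O$, then there is a wall
    $w$ with $Z\subset L(w)$ and $\overline{L(w)}\subset O$.
  \item Every Z-set $Z$ of $X$ lies in a core.  If $Z\subset L(w)$,
    then the core can be chosen inside $L(w)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For (1), write $Z=g(M\times\{-1\})$ and take the wall of
  $g\circ(1\times\rho_r)$ with $r$ close to $-1$.

  For the second statement of (2), we may translate by $G$ and assume
  that $L(w)=M\times[-1,0)$.  Then $Z$ and $M\times\{0\}$ are disjoint
  Z-sets of $N=M\times[-1,0]$.  By Theorem~\ref{thm:Z}(2), the
  projection $Z\to M\times\{-1\}$ is homotopic to an embedding $j$
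  into $M\times\{-1\}$.  As a map into $N$, this is a Z-embedding
  homotopic to the inclusion.  Apply Theorem~\ref{thm:Z}(3) with
  $B=Z\sqcup(M\times\{0\})$.  We obtain a homeomorphism $\phi$ of $N$
  that equals $j$ on $Z$ and the identity on $M\times\{0\}$.  Extend
  it to $X$ by the identity.  Then $\phi^{-1}(M\times\{-1\})$ is a
  core that contains $Z$ and lies in $L(w)$.  The first statement is
  proved in the same way with $N=X$ and $B=Z$.
\end{proof}

\begin{prop}\label{prop:fill}
  Every reduced real $p$-cycle $z$ of $\sW_\bullet$ is the boundary of
  a chain of $\ell^1$-norm at most $(p+2)\|z\|_1$.  Consequently,
  bounded $0$-cocycles on $\sW_\bullet$ are constant, and every
  bounded $(p+1)$-cocycle $c$ has a primitive of norm at most
  $(p+2)\|c\|_\infty$.
\end{prop}
\begin{proof}
  Let $\Phi$ be the finite set of walls occurring in $z$.  Working
  upward through $\Phi$, use Lemma~\ref{lem:cores}(2) to choose cores
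  $Z_w\subset L(w)$ such that $Z_{w'}\subset Z_w$ whenever $w'<w$.
  All the $Z_w$ lie in one core, and hence in $L(u)$ for some wall
  $u$.  Working downward through $\Phi$, use Lemma~\ref{lem:cores}(1)
  to choose walls $\hat w$ with
  \[
  Z_w\subset L(\hat w),\qquad
  \overline{L(\hat w)}\subset L(w)\cap L(u)\cap
  \bigcap_{w'\in\Phi,\ w<w'}L(\hat w').
  \]
  This is possible because the set on the right is an open
  neighborhood of $Z_w$.  Thus $\hat w<w$ and $\hat w<u$, and
  $w\mapsto\hat w$ preserves the order.

  On chains of elements of $\Phi$, define
  \begin{align*}
    \Pi(w_0,\dots,w_p)&=\sum_{i=0}^p(-1)^i
    (\hat w_0,\dots,\hat w_i,w_i,\dots,w_p),\\
    \Sigma(w_0,\dots,w_p)&=(-1)^{p+1}(\hat w_0,\dots,\hat w_p,u).
  \end{align*}
  The prism and cone formulas give $\partial\Pi z=z-\hat z$ and
  $\partial\Sigma z=\hat z$.  So $\Pi z+\Sigma z$ is the required
  filling.

  The case $p=0$ shows that $\sW_\bullet$ is connected.  A
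  $(p+1)$-cocycle $c$ vanishes on cycles, since these are boundaries.
  Hence $\partial y\mapsto c(y)$ is a well-defined functional on the
  $p$-boundaries, of norm at most $(p+2)\|c\|_\infty$.  The
  Hahn--Banach theorem extends it to a primitive of $c$ with the same
  bound.
\end{proof}

\subsection{Orbits and stabilizers}\label{sec:orbits}

Let $\pi\colon X\to M$ be a homeomorphism homotopic to the projection.
Then each $g\in G$ is homotopic to $(\pi g\pi^{-1})\times1$.  So for
each $\epsilon\in\sE$ we may fix a homeomorphism $\alpha_\epsilon$ of
$M$ such that $\alpha_\epsilon\times1$ represents $\epsilon$.  The
\emph{standard wall} $s(\epsilon,r)$ is the wall of
$\alpha_\epsilon\times\rho_r$.  It has class $\epsilon$ and left side
$M\times[-1,r)$.

\begin{prop}\label{prop:straighten}
  Let $w_0<\dots<w_p$ be a chain of walls, and let
  $-1<r_0<\dots<r_p<1$.  There is an element of $G$, homotopic to the
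  identity, that carries each $w_i$ to $s(\kappa(w_i),r_i)$.
\end{prop}
\begin{proof}
  We treat the walls in descending order.  The group $G$ is transitive
  on walls, and an element carrying $w_p$ to a wall of the same class
  is homotopic to the identity.  This disposes of $w_p$.

  Suppose that $w_{i+1},\dots,w_p$ are already standard.  Put
  $N=M\times[-1,r_{i+1}]$ and $\partial N=M\times\{r_{i+1}\}$.  Let
  $g$ and $g'$ represent $w_i$ and $s(\kappa(w_i),r_i)$.  For some
  $\eta>0$, both carry $M\times[-1,\eta)$ into $N\setminus\partial N$.
  Their restrictions to $M\times\{-1\}$ are Z-embeddings into $N$.
  These are homotopic in $X$ because the classes agree, and hence in
  $N$ because $N$ is a retract of $X$.  Theorem~\ref{thm:Z}(3), with
  $B=(M\times\{-1\})\sqcup\partial N$, gives a homeomorphism $\phi$ of
  $N$ that is the identity on $\partial N$ and satisfies $\phi g=g'$
  on $M\times\{-1\}$.

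  We correct $\phi$ twice using Lemma~\ref{lem:collar}.  First take a
  collar $c$ of $\partial N$ so short that the images of $c$ and
  $\phi c$ miss $g'(M\times\{-1\})$.  Applying the lemma to $\phi c$
  and $c$, we may assume that $\phi$ is the identity near
  $\partial N$.  Next apply it to the restrictions of $\phi g$ and
  $g'$ to $M\times[-1,\eta)$.  This correction is compactly supported
  in $N\setminus\partial N$, and afterward $\phi g=g'$ on
  $M\times[-1,\eta/2]$.

  Extend $\phi$ to $X$ by the identity.  It fixes $w_{i+1},\dots,w_p$
  and carries $w_i$ to $s(\kappa(w_i),r_i)$.  It is homotopic to the
  identity because it fixes $\partial N$ pointwise.  In particular it
  does not change the classes of the remaining walls, and the
  induction continues.
\end{proof}

A group is \emph{boundedly acyclic} if $H^k_b$ vanishes for all $k>0$.
We use the following criterion, which extends work of Monod
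\cite{Mon22}.

\begin{thm}[\cite{CFLM}]\label{thm:ccc}
  Suppose that for every finitely generated subgroup $\Gamma$ of a
  group there is an element $\theta$ of that group such that $\Gamma$
  commutes with $\theta^j\Gamma\theta^{-j}$ for all $j\geq1$.  Then
  the group is boundedly acyclic.
\end{thm}

\begin{cor}\label{cor:orbits}
  Let $\Lambda\le\sE$, and let $G_\Lambda$ be its preimage in $G$.
  \begin{enumerate}
  \item The map $\kappa$ induces bijections
    $G_\Lambda\backslash\sW_p\to\Lambda\backslash\sE^{p+1}$.
  \item For each $p$, the stabilizers in $G_\Lambda$ of the
    $p$-simplices are all isomorphic, and they are boundedly acyclic.
  \end{enumerate}
\end{cor}
\begin{proof}
  Standard chains realize every tuple of classes.  By
  Proposition~\ref{prop:straighten}, two chains with the same classes
  differ by an element of the kernel of $G\to\sE$.  This proves (1).

  The stabilizer in $G$ of a standard chain consists of the
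  homeomorphisms that are the identity near each $M\times\{r_i\}$.  It
  lies in the kernel of $G\to\sE$, and it is isomorphic to
  \[
  \Hd(M\times[0,1))\times\Hd(M\times\bR)^p\times\Hd(M\times[0,1)).
  \]
  Theorem~\ref{thm:Z}(1) and \eqref{eq:halfplane} give
  $M\times[0,1)\cong M\times[0,1)\times\bR$.  So each factor satisfies
  the hypothesis of Theorem~\ref{thm:ccc}, by
  Lemma~\ref{lem:displace}.  That hypothesis passes to finite
  products, which proves (2).
\end{proof}

\subsection{The projection is an isomorphism in bounded
  cohomology}\label{sec:bounded-proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
  For a group $\Gamma$ acting on a semisimplicial set $V_\bullet$,
  form the double complex
  $D^{p,q}=\ell^\infty(V_p\times\Gamma^{q+1})^\Gamma$.  It has two
  augmentations
  \begin{equation}\label{eq:edges}
    \ell^\infty(\Gamma^{\bullet+1})^\Gamma\longrightarrow\Tot D
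    \longleftarrow\ell^\infty(V_\bullet)^\Gamma,
  \end{equation}
  and the complex on the left computes $H^*_b(\Gamma)$.  We claim that
  both maps are quasi-isomorphisms for
  $(\Gamma,V_\bullet)=(G_\Lambda,\sW_\bullet)$.

  For fixed $q$, the complex $D^{\bullet,q}$ consists of bounded
  families of cochains on $\sW_\bullet$, indexed by
  $\Gamma\backslash\Gamma^{q+1}$.  The uniform bounds of
  Proposition~\ref{prop:fill} show that its cohomology is
  $\ell^\infty(\Gamma^{q+1})^\Gamma$, concentrated at $p=0$.  So the
  left map is a quasi-isomorphism.

  For fixed $p$, the complex $D^{p,\bullet}$ consists of bounded
  families of cochains in the complexes
  $\ell^\infty(\Gamma^{\bullet+1})^{\Gamma_\sigma}$, where $\sigma$
  runs over orbit representatives in $\sW_p$ and $\Gamma_\sigma$ is
  the stabilizer.  A $\Gamma_\sigma$-equivariant retraction
  $\Gamma\to\Gamma_\sigma$ gives a chain homotopy equivalence between
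  each of these and the standard bounded complex of $\Gamma_\sigma$.
  The norms of the maps and homotopies depend only on the degree.  By
  Corollary~\ref{cor:orbits}(2) and the open mapping theorem, cocycles
  of positive degree therefore have primitives with a bound that is
  independent of $\sigma$.  Hence the cohomology of $D^{p,\bullet}$ is
  $\ell^\infty(\sW_p)^\Gamma$, concentrated at $q=0$, and the right
  map is a quasi-isomorphism.

  The same reasoning applies to $(\Lambda,\sE^{\bullet+1})$.  There
  the stabilizers are trivial, and coning to a fixed vertex gives
  uniform fillings.  The projection $G_\Lambda\to\Lambda$ and the
  equivariant map $\kappa\colon\sW_\bullet\to\sE^{\bullet+1}$ induce a
  map from the diagram \eqref{eq:edges} for
  $(\Lambda,\sE^{\bullet+1})$ to the one for
  $(G_\Lambda,\sW_\bullet)$.  It is an isomorphism on the right-hand
  terms by Corollary~\ref{cor:orbits}(1).  Therefore it is a
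  quasi-isomorphism on the left-hand terms, as required.  The last
  statement of the theorem follows because $\sE(Q)$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MW}]
  The group $\sH_\Lambda(M)$ is a union of components of $\sH(M)$, so
  $\sH_\Lambda(M)/\Hd_\Lambda(M)=F(M)$.  By Theorem~\ref{thm:main},
  restriction from $B\sH_\Lambda(M)$ to $B\Hd_\Lambda(M)$ is an
  isomorphism on real cohomology.  Suppose that the restriction of
  $\xi$ is bounded.  By Theorem~\ref{thm:bounded}, it is the pullback
  of a bounded class $\beta$ of $\Lambda$.  Then $\xi$ and the
  pullback of $\beta$ to $B\sH_\Lambda(M)$ have the same restriction,
  so they are equal.  The converse holds because pullbacks of bounded
  classes are bounded.
\end{proof}

\begin{thebibliography}{dlHM83}

\bibitem[And62]{And62} R.~D. Anderson, \emph{On homeomorphisms as
  products of conjugates of a given homeomorphism and its inverse},
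  Topology of 3-manifolds and related topics, Prentice-Hall, 1962,
  231--234.

\bibitem[Ber89]{Ber89} A.~J. Berrick, \emph{Universal groups, binate
  groups and acyclicity}, Group theory (Singapore, 1987), de Gruyter,
  1989, 253--266.

\bibitem[BHW22]{BHW22} J.~Bowden, S.~Hensel, and R.~Webb,
  \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer.
  Math. Soc. \textbf{35} (2022), 211--231.

\bibitem[CFLM]{CFLM} C.~Campagnolo, F.~Fournier-Facio, Y.~Lodha, and
  M.~Moraschini, \emph{An algebraic criterion for the vanishing of
  bounded cohomology}, arXiv:2311.16259.

\bibitem[Cha76]{Cha76} T.~A. Chapman, \emph{Lectures on Hilbert cube
  manifolds}, CBMS Regional Conference Series in Mathematics 28, Amer.
  Math. Soc., 1976.

\bibitem[FV76]{FV76} A.~Fathi and Y.~M. Visetti, \emph{Deformation of
  open embeddings of $Q$-manifolds}, Trans. Amer. Math. Soc.
  \textbf{224} (1976), 427--435.

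\bibitem[FMN]{FMN} F.~Fournier-Facio, N.~Monod, and S.~Nariman,
  \emph{The bounded cohomology of transformation groups of Euclidean
  spaces and discs}, arXiv:2405.20395.

\bibitem[GJO]{GJO} N.~Gurski, N.~Johnson, and A.~M. Osorno,
  \emph{2-categorical opfibrations, Quillen's Theorem B, and
  $S^{-1}S$}, arXiv preprint, 2020.

\bibitem[dlHM83]{dlHM83} P.~de~la Harpe and D.~McDuff, \emph{Acyclic
  groups of automorphisms}, Comment. Math. Helv. \textbf{58} (1983),
  48--71.

\bibitem[Kel31]{Kel31} O.-H. Keller, \emph{Die Homoiomorphie der
  kompakten konvexen Mengen im Hilbertschen Raum}, Math. Ann.
  \textbf{105} (1931), 748--758.

\bibitem[Kup]{Kup} A.~Kupers, \emph{Three applications of delooping to
  $h$-principles}, arXiv:1701.06788.

\bibitem[Mat71]{Mat71} J.~N. Mather, \emph{The vanishing of the
  homology of certain groups of homeomorphisms}, Topology \textbf{10}
  (1971), 297--298.

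\bibitem[MM85]{MM85} S.~Matsumoto and S.~Morita, \emph{Bounded
  cohomology of certain groups of homeomorphisms}, Proc. Amer. Math.
  Soc. \textbf{94} (1985), 539--544.

\bibitem[McD80]{McD80} D.~McDuff, \emph{The homology of some groups of
  diffeomorphisms}, Comment. Math. Helv. \textbf{55} (1980), 97--129.

\bibitem[Mon22]{Mon22} N.~Monod, \emph{Lamplighters and the bounded
  cohomology of Thompson's group}, Geom. Funct. Anal. \textbf{32}
  (2022), 662--675.

\bibitem[MN23]{MN23} N.~Monod and S.~Nariman, \emph{Bounded and
  unbounded cohomology of homeomorphism and diffeomorphism groups},
  Invent. Math. \textbf{232} (2023), 1439--1475.

\bibitem[Nar20]{Nar20} S.~Nariman, \emph{A local to global argument on
  low dimensional manifolds}, Trans. Amer. Math. Soc. \textbf{373}
  (2020).

\bibitem[Nar]{Nar} S.~Nariman, \emph{Thurston's fragmentation and
  c-principles}, arXiv:2011.04156.

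\bibitem[Ren71]{Ren71} P.~L. Renz, \emph{The contractibility of the
  homeomorphism group of some product spaces by Wong's method}, Math.
  Scand. \textbf{28} (1971), 182--188.

\bibitem[Seg78]{Seg78} G.~Segal, \emph{Classifying spaces related to
  foliations}, Topology \textbf{17} (1978), 367--382.

\bibitem[ST96]{ST96} V.~Sergiescu and T.~Tsuboi, \emph{Acyclicity of
  the groups of homeomorphisms of the Menger compact spaces}, Amer. J.
  Math. \textbf{118} (1996), 1299--1312.

\bibitem[Sie72]{Sie72} L.~C. Siebenmann, \emph{Deformation of
  homeomorphisms on stratified sets}, Comment. Math. Helv. \textbf{47}
  (1972), 123--163.

\bibitem[Thu74]{Thu74} W.~Thurston, \emph{Foliations and groups of
  diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974),
  304--307.

\bibitem[Var85]{Var85} K.~Varadarajan, \emph{Pseudo-mitotic groups},
  J. Pure Appl. Algebra \textbf{37} (1985), 205--213.

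\bibitem[Won67]{Won67} R.~Y.~T. Wong, \emph{On homeomorphisms of
  certain infinite dimensional spaces}, Trans. Amer. Math. Soc.
  \textbf{128} (1967), 148--154.

\end{thebibliography}

\end{document}
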